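# Minimal entropy rigidity for irreducible symmetric spaces of large rank

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For a closed Riemannian $n$-manifold $(N,g)$, let $h(g)$ be the exponential growth rate of the volume of balls in the universal cover, and put
$$\operatorname{ent}(N,g)=h(g)^n\operatorname{Vol}(N,g).$$
The Entropy Rigidity Conjecture of Katok, Gromov and Besson–Courtois–Gallot predicts that locally symmetric metrics of noncompact type minimize this quantity ([BCG3, Question 5], [CF3, Conjecture 1]).

Besson–Courtois–Gallot proved it in rank one [BCG2] (see [Ru] for the Cayley plane), and within a conformal class in higher rank [BCG1]. Connell–Farb [CF1] proved it for products of rank one spaces of dimension at least three, a case announced in [BCG3]. Products of hyperbolic planes are the subject of [Me]. For irreducible spaces of higher rank, [CF2] gives a degree theorem with a nonsharp constant. We know of no published case of the conjecture for such a space. Here we prove it for almost all of them.

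**Statement of result.**

**Theorem A (Minimal entropy rigidity in large rank).** *There is a constant $r_0$ with the following property. Let $(M,g_0)$ be a closed oriented $n$-manifold covered by an irreducible symmetric space $X$ of noncompact type and rank at least $r_0$. If $X$ belongs to $SO(p,q)$, $SU(p,q)$ or $Sp(p,q)$, with $p\le q$, assume that $q\le p+p^{1/3}$ or $q\ge r_0p$. Then every continuous map $f:N\to M$ from a closed connected oriented Riemannian $n$-manifold satisfies*
$$\operatorname{ent}(N,g)\ge|\deg f|\operatorname{ent}(M,g_0).$$
*If $\deg f\ne0$, equality holds exactly when $f$ is homotopic to a locally homothetic covering.*

**Remarks.**

1. In large rank the theorem covers every split, quasi-split or complex simple group, as well as $SL_m(\mathbb H)$ and $SO^*(2m)$. In particular it covers the Siegel spaces.
2. The number of irreducible spaces of dimension at most $D$ has order $D\log D$. The theorem applies to all but $O(D)$ of them.
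3. This falls short of the full conjecture. We do not treat small rank, reducible spaces, or the Grassmannians with $p+p^{1/3}<q<r_0p$. We have not computed $r_0$.

**Outline of the proof.** As in [BCG2, CF1], we map $\widetilde N$ to measures on the Furstenberg boundary, and then map measures to $X$. We need an equivariant map of the second kind whose Jacobian is at most one. In rank one the barycenter works, because the Hessian of a Busemann function is quadratic in its gradient. That identity fails in higher rank, and we modify the barycenter three times to pay for the failure. The first modification (§3) handles errors small compared with the rank. The second (§4) handles errors small compared with the dimension. The third (§5) handles the rest. In §6 we deal with nearly singular Hessians.

**New features.**

- The scores of our measures are bounded pointwise, so the Jacobian may be computed with respect to a reweighted measure. This lets us use the curvature identity behind Matsushima's vanishing theorem [Ma].
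- The spectral projections of a flag satisfy a Volterra equation with a positivity property (Lemma 2.1).
- We split a concentrated measure into clusters, take a barycenter on each Grassmannian separately, and average the results by a center of mass [Ka]. No sharpness is lost, because nested subspaces are the most correlated ones. Grassmannian barycenters and their regularization come from statistics [AMR, DT]. The splitting is an energy increment argument with Gaussian observations, in the spirit of [El].

Section 6 is a nonlinear version of the eigenvalue matching of [CF2].

## 2. The Furstenberg boundary of a classical symmetric space

The letters $c,C$ denote positive absolute constants, and $o(1)$ tends to zero uniformly as $r_0\to\infty$. We write $|\cdot|$ for Hilbert space norms. The operator, Hilbert–Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$. We write $\mu(\phi)=\int\phi\,d\mu$.

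### 2.1 Patterson–Sullivan measures

Let $X=G/K$ have rank $r$, base point $o$ and Cartan decomposition $\mathfrak k\oplus\mathfrak p$. Let $e_i$ be an orthonormal basis of $\mathfrak p$. Let $\nu_x$ be the probability measure on the Furstenberg boundary $\partial_FX$ invariant under the stabilizer of $x$, and put $\nu=\nu_o$.

The function $x\mapsto\log(d\nu_x/d\nu)(\xi)$ has gradient $v(\xi)$ and Hessian $-A(\xi)$ at $o$. Here $v$ runs over the $K$-orbit of the sum of the positive roots, $A=|\operatorname{ad}v|$ on $\mathfrak p$, and $\operatorname{tr}A=|v|^2=h(g_0)^2$. Scale the metric so that $h(g_0)^2=n$. By irreducibility,
$$\nu(v)=0,\qquad \nu(v\otimes v)=\nu(A)=1.$$

For a function $\phi$ on $\partial_FX$ put $\partial_Y\phi(\xi)=\frac{d}{dt}\big|_0\phi(e^{tY}\xi)$. For $Y\in\mathfrak p$ put $Z_Y=\partial_Y-\langle v,Y\rangle$. These operators give the action of $\mathfrak p$ on densities, on which the Casimir element vanishes. Thus, for an orthonormal basis $k_a$ of $\mathfrak k$,
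$$\nu(Z_Y\phi)=0,\qquad [Z_Y,Z_{Y'}]=-\partial_{[Y,Y']},\qquad \sum Z_i^2=\sum\partial_{k_a}^2. \tag{1}$$
We have $\partial_Yv=AY$. At a given $\xi$, $\partial_Y=\partial_k$ for a partial isometry $Y\mapsto k$ from $\mathfrak p$ to $\mathfrak k$. For $\mathfrak p$-valued $w$ define
$$\operatorname{div}w=\sum_i Z_i\langle w,e_i\rangle .$$

### 2.2 Matrix models

Since $r$ is large, $G$ is classical. Use its standard representation on $\mathbb C^d$, with $\mathfrak p$ consisting of Hermitian matrices. For $SL_m(\mathbb F)$, $SO_m(\mathbb C)$ and $Sp_{2m}(\mathbb C)$ set $J=0$ and $\theta=\frac12$. In the other cases $\mathfrak p$ anticommutes with $J=\operatorname{diag}(1_{\theta d},-1_{(1-\theta)d})$, where $\theta\le\frac12$. Put $a=\frac12-\theta$. Then $r\asymp\theta d$ and $n\asymp\theta d^2$.

The hypothesis of Theorem A gives two cases: the *balanced* case $ad\le Cr^{1/3}$, and the *thin* case $\theta=o(1)$.

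The spectrum of $v$ is symmetric about zero. Put $\gamma=2\|v\|$. For $j\le\theta d$ the $j$th largest eigenvalue is $\gamma(\frac12-\frac jd)+O(1/d)$. Our normalization gives $\gamma\asymp1$. The metric extends to all matrices as $c_d\operatorname{Re}\operatorname{tr}(Y^*Y')$, with $c_d\asymp d$.

Let $\tau=d^{-1}\operatorname{tr}$. There is $\gamma'\asymp1$ such that every matrix $Y$ satisfies
$$\sum e_iYe_i=\gamma'\big(\tau(Y)-\tau(JY)J\big)+d^{-1}\mathcal E(Y),\tag{2}$$
where $\mathcal E$ is bounded for both $|\cdot|$ and $\|\cdot\|$. Indeed, up to scalars, $\mathfrak p$ is cut out of the Hermitian matrices by at most two involutions, of the forms $e\mapsto-JeJ$ and $e\mapsto\pm Ue^TU^{-1}$. Averaging over them gives (2), and the transposes contribute $\mathcal E$.

It follows that $\sum e_i^2\le C$, and that $\sum e_i^2\le C\theta$ where $J=-1$. In the balanced case it also follows that
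$$\sum|[e_i,Y]|^2\ge c|Y-\tau(Y)|^2\qquad(Y\text{ Hermitian}).\tag{3}$$

Let $P_t^\pm$ be the spectral projection of $\pm v$ for the eigenvalues above $\gamma(\frac12-t)$. The ranges of $P_t=P_t^+$ form the flag $\xi$, and
$$\partial_YP^\pm=\pm\big(P^\pm Y(1-P^\pm)+(1-P^\pm)YP^\pm\big).$$

### 2.3 A Volterra identity

For $0<t<\theta$ put $\chi(t)=(1-t/\theta)^{1/4}$ and $\mathsf D_t=\frac12-t-aJ\ge\theta-t$. Let $\mathcal H$ be the Hilbert space of pairs of matrix-valued functions $m=(m_t^\pm)$, with
$$|m|^2=\sum_\pm\int_0^\theta\chi\,\langle m^\pm,\mathsf Dm^\pm\rangle\,dt .$$
Put $\psi(\xi)=(P_t^\pm-\nu(P_t^\pm))\in\mathcal H$. Define a symmetric $\mathfrak p$-valued form $\mathcal B$, and operators $\mathcal B_i$, by
$$\langle\mathcal B(m,m'),e_i\rangle=\langle m,\mathcal B_im'\rangle=\sum_\pm\mp\int_0^\theta\chi\,\langle m^\pm,e_im'^\pm\rangle\,dt .$$

**Lemma 2.1.** *We have*
$$|\mathcal B(m,\psi)|^2+\sum_i|\mathcal B(m,\partial_i\psi)|^2\le C|m|^2,\qquad\sum_i|\mathcal B_i\psi|^2\le Cr^2 .$$
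*Moreover,*
$$\operatorname{div}\mathcal B(m,\psi)=\langle m,\mathcal A\psi+\mathcal A'v+\varphi_1\rangle .$$
*Here $\mathcal A,\mathcal A'$ are fixed linear maps with $\langle m,\mathcal Am\rangle\ge\frac\gamma2|m|^2$ and $\|\mathcal A'\|\le C\sqrt\theta$. The function $\varphi_1$ is $K$-equivariant, $\nu(\varphi_1)=0$, and $|\varphi_1|^2\le C\theta$.*

*Proof.* The bounds follow from Cauchy–Schwarz, using $\int\chi/(\theta-t)=4$, $\sum(\partial_iP)^2\le C$ and $\sum e_i\mathsf D_t^{-1}e_i\le C\theta/(\theta-t)$.

We have $vP_t=\gamma\big((\frac12-t)P_t+\int_0^tP\big)$. By (2),
$$\sum e_i\partial_iP_t=\gamma'\big(\tau(P_t)+(1-2t+2aJ)P_t\big)$$
up to an error of squared norm $O(\theta)$. The trace of $\sum e_iZ_iP_t$ is constant and has mean zero. At $t=\theta/2$ this gives $\gamma'=\gamma/4+O(1/d)$. The same computation applies to $P^-$, so
$$\sum e_iZ_i\psi_t^\pm=\mp\frac\gamma2\Big(\mathsf D_t\psi_t^\pm+2\int_0^t\psi^\pm\Big)+v\,\nu(P_t^\pm)+\text{error}.$$
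The error has mean zero and squared norm $O(\theta)$. The three terms define $\mathcal A,\mathcal A',\varphi_1$.

With $y=\int_0^tm$ we have $\int2\chi\langle m,y\rangle=-\int\chi'|y|^2\ge0$, which gives the bound for $\mathcal A$. Since $\nu(P_t^\pm)\le C\theta$ where $J=-1$, we have $|\mathsf D_t^{-1/2}Y\nu(P_t^\pm)|^2\le C\theta|Y|^2/(\theta-t)$ for $Y\in\mathfrak p$. This gives the bound for $\mathcal A'$. ∎

Choose $C_0$ with $\|\mathcal A'\|\le\gamma C_0\sqrt\theta/16$, and put $\Psi=(\psi,C_0\sqrt\theta\,v)$. Then
$$|\Psi|\le Cr,\quad|\partial_Y\Psi|\le C\sqrt\theta\,|Y|,\quad\|\nu(\Psi\otimes\Psi)\|\le C,\quad\|\nu(\Psi\otimes\Psi)\|_2\le Cr.\tag{4}$$
The last two bounds follow from Schur's lemma, because every nontrivial $K$-constituent of the matrix algebra has dimension at least $cr^2$.

### 2.4 The Hessian

In the balanced case put $\Sigma=\frac14(v^2\nu(v^2)^{-1}-1)$. In the thin case multiply this by $1+J$. Let $A_0Y$ be the projection of $\Sigma Y+Y\Sigma$ to $\mathfrak p$.

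**Lemma 2.2.** *Let $1/\ell\le r$ be a positive integer. Then $A=1+A_0+A_1+A_2+A_3$, where the $A_i$ are equivariant with mean zero, and the following hold.*

1. *In the balanced case $A_1=0$. In the thin case $\|A_1\|\le C\theta$, and $A_1$ is the image of $\psi$ under a linear map of norm at most $C\sqrt\theta$.*
2. *$A_2$ is the image of $\Psi\otimes\Psi-\nu(\Psi\otimes\Psi)$ under a linear map of norm at most $C\ell^{-5/4}/r$.*
3. *$\|A_3\|_2^2\le C\theta^2(r^2\ell^3+r^{2/3})$.*
4. *$A_2+A_3$ is independent of $\ell$. In the thin case it is a bounded multiple of the centered operator $Y\mapsto vYv$, plus an operator $E$ with $\|E\|\le C\theta$ and $\|E\|_2\le C\theta r$.*

*The norms of the linear maps refer to Hilbert–Schmidt norms.*

*Proof.* Put $S_t=P_t^++P_t^-$, $O_t=P_t^+-P_t^-$ and $\mathring S_t=S_t-\nu(S_t)$. With integrals over $(0,\frac12)$, we have $v=\gamma\int O_t$ and $v^2=\gamma^2\int(1-2t)S_t$. Hence
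$$AY=\gamma\int\big(Y-(1-S_t)Y(1-S_t)-O_tYO_t\big)\,dt.\tag{5}$$
Let $\varsigma=(1-\theta)^2/4+\theta^2/12$. Averaging (5) with the help of (2) gives $\gamma^{-1}=2\varsigma/(1-\theta)+O(1/d)$. Also $\nu(v^2)=\gamma^2\varsigma+O(1/d)$ where $J\ge0$.

Consider the terms of $A-A_0$ that are linear in $\mathring S_t$. In the balanced case their coefficients are $O(a+1/d)$, and we put them in $A_3$. In the thin case the coefficient of the block $J=1$ is $-\gamma(\theta-t)/(1-\theta)+O(1/d)$. That of the block $J=-1$ is $\gamma(1-t/\theta)+O(1/r)$. Both terms vanish for $t>\theta+C/d$. The displayed parts, for $t<\theta$, form $A_1$, and the errors go into $A_3$. The bounds follow from those for $\sum e_i^2$.

There remains the operator given by the tensor $\int(\mathring S^{\otimes2}+O^{\otimes2})$. Its Hilbert–Schmidt norm is at most $C/d$ times the norm of the tensor. Assertion 4 follows because, in the thin case, $O_t$ is constant for $t>C\theta$.

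Divide $(0,\theta)$ into intervals $I_0,I_1,\dots$ of length $\theta\ell$, numbered from the right, and extend $I_0$ to $\frac12$. On each interval replace $O$ and $\mathring S$ by their averages, but omit the term $\mathring SY\mathring S$ on $I_0$. After centering, this defines $A_2$.

For $i\ge1$ the averages are images of $\psi$ under maps of squared norm at most $C/(|I_i|\theta(i\ell)^{5/4})$. On $I_0$ use $\int_{I_0}O=v/\gamma-\int_0^{\theta(1-\ell)}O$. This is the image of $\Psi$ under a map of squared norm at most $C(\theta^{-1}+\ell^{-1/4})$. Summing gives assertion 2.

The deviations from the averages are supported on mutually orthogonal subspaces of dimension $O(\ell r)$. They contribute at most $C\ell^{-1}(\ell r)^2(\ell\theta)^2$ to $\|A_3\|_2^2$. In the omitted term, one factor has squared Frobenius norm $O(\ell r)$ and vanishes for $t>\theta+C/d$. The other has squared Frobenius norm $O(r)$. So this term satisfies the same bound. ∎

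## 3. The weighted barycenter of a measure

Put $\Theta_0=r^{1.05}$. Let $\varphi_2$ be the centering of $\Theta_0^{-1/2}(\varphi_1\otimes\Psi+\sum\mathcal B_i\psi\otimes\partial_i\Psi)$. Let $\varphi_3=r^{0.01}A_3$, taken with $\ell\asymp r^{-4/11}$. Then $\varphi=(\varphi_1,\varphi_2,\varphi_3)$ satisfies
$$|\varphi|^2\le\varepsilon\theta^2d,\qquad\varepsilon=Cr^{-0.05}.$$
It takes values in a $K$-module $\mathcal W$ without fixed vectors, whose constituents occur in matrices or in their tensor square.

Define $R$ on $\mathfrak p\otimes\mathcal W$ by $\langle R(Y\otimes b),Y'\otimes b'\rangle=\langle[Y,Y']b,b'\rangle$. Thus $R=-\sum k_a\otimes k_a$. Its largest eigenvalue is an inner product of highest weights, so $\mathsf P=C_1/d-R\ge0$ for an absolute $C_1$.

The Casimir operator of $K$ is at most $C$ on $\mathcal W$. Moreover,
$$\sum_{i,j}|[e_i,e_j]b|^2=\sum_a\|\operatorname{ad}k_a|_{\mathfrak p}\|_2^2\,|k_ab|^2\ge c\theta|b|^2\tag{6}$$
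for a basis adapted to the ideals of $\mathfrak k$. Indeed, each constituent is nontrivial on a simple ideal. For that ideal, one of $\|\operatorname{ad}k_a|_{\mathfrak p}\|_2^2$ and the Casimir eigenvalue is at least $c$, and the other is at least $c\theta$.

For a probability measure $\mu$ put $b=\mu(\varphi)$ and $\mathbf z=\sum e_j\otimes\mu(Z_j\varphi)$. Define $\mathsf V:\mathcal W\to\mathfrak p$ by $\langle\mathsf Vb',Y\rangle=\theta^{-1}\langle\mathsf P(Y\otimes b'),\mathbf z\rangle$, and set $W_0=\mathsf Vb$. Its variation is $\dot W_0=\dot\mu(w_0)$, where
$$w_0=\omega v+\mathsf Ub+\mathsf V\varphi,\qquad\omega=-\frac{C_1}{\theta d}\langle b,\varphi\rangle,$$
$$\theta\langle\mathsf Ub,Y\rangle=\frac{C_1}d\langle b,\partial_Y\varphi\rangle-\sum_j\langle[Y,e_j]b,\partial_j\varphi\rangle+\langle[Y,v]b,\varphi\rangle .$$
Put $\Gamma=\mu(\operatorname{div}w_0)$ and $D^0Y=\mu(\partial_Yw_0-\omega AY)$.

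**Lemma 3.1.** *We have $\Gamma\ge c|b|^2$ and $|\omega|\le C\sqrt{\varepsilon/d}\,|b|\le C\varepsilon\theta$. Also*
$$|W_0|^2+|w_0-\omega v|^2+\|D^0\|_2^2\le C\varepsilon\Gamma$$
*whenever $\mu(v\otimes v)\le d$. In that case $|W_0|+|w_0-\omega v|\le C\varepsilon\theta\sqrt d$ and $\|D^0\|\le C\varepsilon\theta$.*

*Proof.* By (1) and (6),
$$\theta\Gamma=\langle\mathsf P\mathbf z,\mathbf z\rangle-\frac{C_1}d\sum|k_ab|^2+\frac12\sum|[e_i,e_j]b|^2\ge\langle\mathsf P\mathbf z,\mathbf z\rangle+c\theta|b|^2,$$
since $\theta d\asymp r$ is large. The form $R$ vanishes on simple tensors, so Cauchy–Schwarz for $\mathsf P$ gives $\|\mathsf V\|^2\le C\Gamma/(\theta d)$.

Since $\|\operatorname{ad}Y\|\le C|Y|/\sqrt d$, we have $\|\mathsf U\|\le C\sqrt\varepsilon$. Under the hypothesis on $\mu(v\otimes v)$, the identity $\mathsf V=\mu(\mathsf U)-\frac{C_1}{\theta d}\mu(v\otimes\varphi)$ also gives $\|\mathsf V\|\le C\sqrt\varepsilon$.

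Derivatives of equivariant functions are given by the action of $\mathfrak k$. A single derivative therefore multiplies these bounds by $C/\sqrt d$, and the full gradient multiplies them by $C$. The term $\mu(v\otimes\nabla\omega)$ is estimated using $\mu(v\otimes v)\le d$. ∎

Let $\mathcal P$ be the set of probability measures equivalent to $\nu$. For $\mu\in\mathcal P$, let $0<k_1\le\dots\le k_n$ be the eigenvalues of $\mu(A)$. Fix a small constant $c_*$ and put $j=\lceil\log4n\rceil$. Define
$$\zeta=\zeta_0\Big(\operatorname{tr}\big(c_*\mu(A)^{-1}\big)^j+\operatorname{tr}\big(\mu(v\otimes v)/d\big)^j\Big),$$
where the smooth cutoff $\zeta_0$ is $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. Let $\pi$ be the probability measure proportional to $(1+\zeta\omega)\mu$.

We shall use the following quantities:
$$H=\pi(v\otimes v),\qquad\mathcal G=\|H^{1/2}-1\|_2^2,\qquad\mathcal G_1=|\pi(\Sigma)|^2,\qquad m=\mu(\psi),$$
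$$\Delta=(\mu-\nu)(\Psi\otimes\Psi),\qquad\Theta=(\Theta_0^2+\|\Delta\|_2^2)^{1/2},\qquad\mathcal Q=\|\Delta\|_2^2/\Theta .$$
The total gain that we expect in the Jacobian estimate is
$$\mathcal T=\mathcal G+\mathcal G_1+|m|^2+\mathcal Q+\zeta\Gamma .$$

Translating $\mu(v)+\zeta W_0$ by $G$ gives a vector field $V_\mu$ on $X$. We regard differentials with respect to $\mu$ as operators on $L^2(\pi)$, by means of the variations $\dot\mu=(f-\mu(f))\mu$. An operator has *kernel* $k$ if it is $f\mapsto\pi(kf)$.

**Proposition 3.2.** *The field $V_\mu$ has a unique zero $x(\mu)$. Suppose that $x(\mu)=o$. Then*
$$\mathsf K\,dx=T_0+R_0,\qquad\mathsf K=\pi(A)+D_0,$$
*where $T_0$ has kernel $v+u_0$, and the following hold.*

1. *$\|D_0\|=o(1)$ and $|u_0|+|\mu(v)|\le\sqrt d$. Also $\|D_0\|_2^2+\pi(|u_0|^2)+|\mu(v)|^2=o(\mathcal T)$, and $\operatorname{tr}D_0-\pi\langle v,u_0\rangle\ge\frac12\zeta\Gamma-o(\mathcal T)$.*
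2. *$R_0$ has rank at most one and norm at most $C\sqrt n$. It vanishes unless $\mathcal G\ge cd$.*
3. *$|b|^2\le C(\mathcal G+\zeta\Gamma)$ and $|\pi(\varphi)|\le2|b|$. Also $|\pi(\psi)-m|^2=o(\mathcal T)$ and $\|(\pi-\mu)(\Psi\otimes\Psi)\|_2^2=o(\Theta\mathcal T)$.*

*Proof.* If $\zeta>0$, then $k_1\ge c_*$ and $\mu(v\otimes v)\le d$. The gradient of $\zeta$ on $X$ is $O(d^{-1/2}\log n)$, and its differential on $L^2(\pi)$ is $O(\sqrt r\log n)$. Since $\varepsilon\theta\log n=o(1)$, Lemma 3.1 gives $-\nabla V_\mu\ge\frac12\mu(A)$ as quadratic forms.

Along a ray from the ordinary barycenter of $\mu$, the integral of $\mu(A)(\dot\gamma,\dot\gamma)$ is at most $\sqrt n$. Within a uniform distance the ray therefore meets a point where $\zeta=0$. From there on $V_\mu$ points inward. This proves existence and uniqueness.

We claim that $\zeta<1$ implies $\mathcal G\ge cd$. In that case either $\|H\|\ge cd$, and the claim is clear, or $k_1\le ec_*$. In the second case, some unit vector $Y$ has $\pi(|[Y,v]|^2)\le Cc_*\le\frac14$, whereas $\nu(|[Y,v]|^2)\ge1$. The claim follows from $\|\operatorname{ad}Y\|^2\le C/d$.

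Now differentiate $V_\mu=0$ and divide by $1+\zeta\mu(\omega)$. Assertions 1 and 2 follow from Lemma 3.1 and the identity $\mu(v+\zeta w_0)=\zeta W_0$. The derivatives of $\zeta$ give $R_0$ and a rank-one term of norm $o(1)$ in $D_0$.

The bound on $|b|$ follows from Lemma 3.1 when $\zeta=1$, and from the claim otherwise. The other bounds in assertion 3 follow from the bounds on $\omega$, together with
$$|\pi(\psi)-m|^2\le C\|\omega\|_\infty^2(1+\|\Delta\|_2),\qquad\|(\pi-\mu)(\Psi\otimes\Psi)\|_2\le C\|\omega\|_\infty(r+\|\Delta\|_2).$$
Here we use $\|\Delta\|_2\le C(\mathcal Q+\sqrt{\Theta_0\mathcal Q})$ and $\varepsilon\Theta_0\asymp r$. ∎

From now on we translate $\mu$ so that $x(\mu)=o$. Every construction below is $K$-equivariant, and so defines a $G$-equivariant map.

## 4. Correcting the barycenter

### 4.1 Singular values

Let $T$ be an operator into an $n$-dimensional space, with singular values $\sigma_1\ge\dots\ge\sigma_n$. Put $\operatorname{Jac}T=\prod\sigma_i$ and $\Phi(T)=\sum\phi(\sigma_i)$, where $\phi(s)=s$ for $s\le1$ and $\phi(s)=1+\log s$ for $s\ge1$. Then $\Phi(T)\le\|T\|_1$, and
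$$\log\operatorname{Jac}T=\Phi(T)-n-\sum_{\sigma_i<1}(\sigma_i-1-\log\sigma_i).\tag{7}$$

We use three standard inequalities [Bh, Chapters III–IV].

- (Rotfel'd) Since $\phi$ is concave and increasing, $\Phi(T+T')\le\Phi(T)+\Phi(T')$.
- (Horn) Since $\phi(e^s)$ is convex and increasing, $\Phi(TT'T'')\le\sum\phi(\sigma_i\sigma_i'\sigma_i'')$.
- (Mirsky) $\sum(\sigma_i-\sigma_i')^2\le\|T-T'\|_2^2$.

Put $\Lambda=\sum_{i\le2r}\log^+(c_*/k_i)$.

**Lemma 4.1.** *Let $E$ be an operator on $\mathfrak p$.*

1. *If $\|E\|\le C$ and $E$ has rank $\rho$, then $\Phi(E\,dx)\le C\rho\log(en/\rho)+\Lambda$.*
2. *If $\Phi(E)\le sn$ with $s\le C$, then $\Phi(E\,dx)\le Cs^{1/5}n+\Lambda$.*

*Proof.* The operator $A$ has at most $r+Csn$ eigenvalues below $s$. The sum of the $i$ smallest eigenvalues is a concave function of a symmetric operator. Hence $k_i\ge ci/n$ for $i>2r$.

Also $\|T_0+R_0\|_2^2\le Cn$, and $\phi(st)\le\phi(s)+\log t$ for $t\ge1$. Horn's inequality gives
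$$\Phi(E\,dx)\le\sum_i\phi\big(C\sigma_i(E)(n/i)^{3/2}\big)+\Lambda.$$
Assertion 1 follows at once. For assertion 2, split the sum at $i=s^{1/4}n$. ∎

### 4.2 The second modification

Let $\Delta'$ be the $\mathcal H$-valued component of the operator $\Delta$. With $f$ running over an orthonormal basis of $\mathcal H\oplus\mathfrak p$, put
$$W=\mathcal B(m,m)+\Theta^{-1}\sum_f\mathcal B(\Delta'f,\Delta'f),\qquad F_1(\mu)=e^{\eta W}o.$$
Here $\eta$ is a small constant. Put $z=\Theta/r^2$.

**Proposition 4.2.** *There are $\eta,\delta_0>0$ with the following property. Suppose that $X$ is thin or that $z\le\delta_0$. Then $dF_1=T_1+R_1$, where*
$$\|T_1\|_1\le n-c\mathcal T,\qquad\Phi(R_1)\le C\rho\log(en/\rho)+o(\mathcal T)+C\Lambda .$$
*Here $\rho\le C\|\pi(A_2+A_3)\|_2^2+C$ is an integer, and at most $\rho$ of the $k_i$ are below $c_*$. Moreover, $\min(\rho,2r)\log n=o(\mathcal T)$. Finally, $\rho\log(en/\rho)$ is $o(\mathcal T)$ in the thin case, and at most $Cz^{1/100}\mathcal T$ in the balanced case.*

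*Proof. Step 1: the gain.* Hold $\Theta$ fixed for now. Then $\dot W=\dot\mu(w)$, with
$$w=2\mathcal B(m+\Theta^{-1}\Delta'\Psi,\psi).$$
Put $DY=\mu(\partial_Yw)$. Since $\|\mu(\Psi\otimes\Psi)\|\le C\Theta$, Lemma 2.1 and (4) give
$$|W|^2+\mu(|w|^2)+\|D\|_2^2\le C(|m|^2+\mathcal Q).$$
We also have $\|W\|+\|D\|\le C$. To see this, expand $\Delta'$ as an integral. The entries of $\psi$ have norm at most one, and $\iint\langle\Psi,\Psi'\rangle^2\,d(\mu+\nu)^2\le C\Theta^2$.

Integrate the identity of Lemma 2.1 against $\mu-\nu$. The part of $w$ containing $\Delta'$ contributes at least
$$\frac2\Theta\Big(\frac\gamma2\|\Delta'\|_2^2-\frac\gamma{16}\|\Delta\|_2^2-\sqrt{\Theta_0}\,|b|\,\|\Delta\|_2\Big).$$
We have $2\|\Delta'\|_2^2\ge\|\Delta\|_2^2-C\theta^2\|\mu(v\otimes v)-1\|_2^2$. Since $\theta\|H\|\le C\Theta$, we also have $\theta^2\|H-1\|_2^2\le C\Theta\mathcal G$. Using Proposition 3.2, and adding the part containing $m$, we obtain
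$$\mu(\operatorname{div}w)\ge c(|m|^2+\mathcal Q)-C(\mathcal G+\zeta\Gamma)-o(\mathcal T).\tag{8}$$

*Step 2: the term $A_0$.* Let $\mathsf M$ be the inverse of $Y\mapsto Y+\pi(\Sigma)Y+Y\pi(\Sigma)$, followed by projection to $\mathfrak p$. The projection is needed only for $SL_m(\mathbb F)$. There $\mathsf M^{-1}$ differs from $1+\pi(A_0)$ by a rank-one operator of norm $O(\mathcal G_1/n)$.

Diagonalize $\pi(v^2)\nu(v^2)^{-1}$, with eigenvalues $x_i$. In the balanced case the operator being inverted multiplies the $(i,j)$ entry by the mean of $(1+x_i)/2$ and $(1+x_j)/2$. In the thin case it multiplies by $(1+x_i)/2$, where $i$ is the index with $J=1$. The relevant $x_i$ are bounded, and $\sum_j\pi(|v_{ij}|^2)=x_i\,\nu(v^2)_{ii}$. Use the convexity of $s^{-2}$ and the identity
$$\frac{4x}{(1+x)^2}=1-\Big(\frac{1-x}{1+x}\Big)^2.$$
This gives
$$\pi(|\mathsf Mv|^2)\le n-c\mathcal G_1,\qquad\pi(|\mathsf Mv-v|^2)+\|\mathsf M-1\|_2^2\le C\mathcal G_1.\tag{9}$$

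*Step 3: the rest of the Hessian.* Write $\mathsf K=\mathsf M^{-1}+\pi(A_1)+D_0+E_*$. Thus $E_*$ is $\pi(A_2+A_3)$ plus the rank-one operator of Step 2. We claim that
$$\mathcal N:=\|E_*\|_2^2\le Cz^{1/50}\mathcal T.$$
If $\|\Delta\|_2\le\Theta_0$, use Lemma 2.2 with $\ell\asymp r^{-4/11}$. The two terms contribute at most $Cr^{-12/11}\Theta_0\mathcal T$ and $Cr^{-0.02}|b|^2$. If $\|\Delta\|_2>\Theta_0$, then $\mathcal Q\asymp zr^2$. The choice $\ell\asymp z^{4/11}$ gives $\|\pi(A_2+A_3)\|_2^2\le Cr^2z^{12/11}$. This proves the claim.

Let $E_2$ be the part of $E_*$ with singular values above $\eta$, and let $\rho\le\mathcal N/\eta^2$ be its rank. In the balanced case, either $z\asymp r^{-0.95}$ or $\mathcal T\ge czn$. In both cases the claim gives the stated bound for $\rho\log(en/\rho)$. It also gives $\rho\log n=o(\mathcal T)$ if $z\le r^{-1/2}$. If $z>r^{-1/2}$, then $r\log n=o(\mathcal T)$.

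In the thin case, Lemma 2.2(4) gives $\mathcal N\le C\theta\mathcal G+C\theta^2r^2$. Combined with the claim, this shows $\mathcal N=o(\mathcal T)$. It also gives $\rho\le C_\eta\|H-1\|_2^2/d^2$, whence $d\sqrt\rho\le C_\eta\mathcal G$. So $\rho\log(en/\rho)\le C\sqrt{n\rho}=o(\mathcal T)$, and the other bound follows.

*Step 4: the differential.* Put $\mathsf S=\sinh(\eta\operatorname{ad}W)/(\eta\operatorname{ad}W)$ and $\mathsf B=\cosh(\eta\operatorname{ad}W)-\eta\mathsf SD$. After parallel translation to $o$,
$$dF_1=\mathsf B\,dx+\eta\,\mathsf S\,\dot\mu(w).$$
Write $\mathsf K-E_2=\mathsf M^{-1}+E_1$. Let $T_1$ be obtained by replacing $dx$ with $(\mathsf M^{-1}+E_1)^{-1}T_0$. Its kernel is $(\mathsf M+E)v+u$, where
$$\mathsf M+E=\mathsf B(\mathsf M^{-1}+E_1)^{-1},\qquad u=(\mathsf M+E)u_0+\eta\,\mathsf S(w-\mu(w))\frac{d\mu}{d\pi}.$$
Put
$$\mathsf e^2=\eta^2(|m|^2+\mathcal Q)+\mathcal N+o(\mathcal T),\qquad\mathsf d=(\mathsf e+\eta\sqrt{\mathcal G})(\mathsf e+\sqrt{\mathcal G}+\sqrt{\mathcal G_1}).$$
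Then $\|E\|\le C\eta$ and $\|E\|_2^2+\pi(|u|^2)\le C\mathsf e^2$. Any operator $E'$ satisfies
$$\|E'H^{1/2}\|_2\le\|E'\|_2+\|E'\|\sqrt{\mathcal G},\qquad|\operatorname{tr}E'(H-1)|\le2\|E'\|_2\sqrt{\mathcal G}+\|E'\|\mathcal G .$$
Since $\operatorname{tr}A=n$ and $\operatorname{tr}A_0=0$, we have $\operatorname{tr}(E_1+E_2)=\operatorname{tr}D_0+o(\mathcal T)$. Expanding to first order, and using (9), gives
$$\operatorname{tr}E+\pi\langle v,u\rangle\le-\tfrac12\zeta\Gamma-\eta\,\mu(\operatorname{div}w)+C\mathsf d+\mathcal N/\eta,$$
$$\|T_1\|_2^2\le n-c\mathcal G_1+2\big(\operatorname{tr}E+\pi\langle v,u\rangle\big)+C\mathsf d .$$

Now $2\|T_1\|_1=n+\|T_1\|_2^2-\sum(\sigma_i-1)^2$. By Mirsky's inequality the last sum is at least $\frac14\mathcal G-C(\mathcal G_1+\mathsf e^2)$. Keep a small fixed fraction of that sum and apply (8). Choosing first $\eta$ and then $\delta_0$ small, we get $\|T_1\|_1\le n-c\mathcal T$.

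Three terms were omitted. The term from $E_2$ is covered by Lemma 4.1(1). The term from $R_0$ costs $O(\log n)=o(\mathcal G)$ when it is present. The variation of $\Theta$ gives a rank-one term. By (4) its norm is at most $C\mathcal Q(r/\Theta)\max(1,c_*/k_1)$, so it costs $o(\mathcal T)+\Lambda$.

Finally, if $k_1<c_*$ then $\mathsf K=\mu(A)$. Since $\mathsf K-E_2\ge\frac14$, at most $\rho$ eigenvalues are below $c_*$. ∎

In the thin case we set $F=F_1$. The balanced case needs one more modification.

## 5. Clustered measures

In this section $X$ is balanced. Put $|Y|_\tau^2=\tau(Y^*Y)$, so that $|Y|^2=(\frac43+o(1))n|Y|_\tau^2$. We have $\tau(P_t)=t+o(1)$, and $v=3\int_0^1(P_t-t)\,dt+o(1)$ in operator norm. Errors of size $o(n)$ will be harmless, so we may replace $L^2(\pi)$ by $L^2(\mu)$.

We choose parameters $\delta,\epsilon,f_0,k,\beta,j_*,S_0,S_1,\dots$ in that order, independently of $X$. The parameters $\delta,\epsilon,f_0,\beta$ are small and the others are large, each in terms of the preceding ones.

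### 5.1 The construction

Let $t$ run over $1/k,\dots,(k-1)/k$, and write $\operatorname{avg}$ for the average over this grid. We replace each $t$ by $\tau(P_t)$. Let $c_t$ be weights proportional to $t(1-t)$, with sum one.

The space $X$ is totally geodesic in $\mathcal Y=GL_d(\mathbb C)/U(d)$. For $y=e^Yo$ with $Y$ Hermitian, let $P_t^y$ be the projection onto $e^{-Y}\operatorname{ran}P_t$. Let $B_t(y,\xi)$ be the convex Busemann function that vanishes at $o$ and has differential $-\tau((P_t^y-t)\,\cdot\,)$.

For a probability measure $\lambda$, let $y_t=e^{Y_t}o$ minimize
$$\lambda(B_t(y,\cdot))+\tfrac\beta2\tau(\cosh2Y).\tag{10}$$
This function has Hessian at least $2\beta$. At its minimum,
$$\bar P_t:=\lambda(P_t^{y_t})=t+\beta\sinh2Y_t .$$
In particular $\|Y_t\|\le L:=\log(2/\beta)$. Put $\kappa_t=\beta\cosh2Y_t$ and $\mathring P_t=P_t^{y_t}-\bar P_t$. Give $\mathring P=(\mathring P_t)_t$ the norm $(\operatorname{avg}|\cdot|_\tau^2)^{1/2}$. Its covariance $\mathsf C_\lambda$ has trace at most one.

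Let $\xi$ have law $\mu$, and put $\lambda_0=\mu$. Given $\lambda_j$, observe $S_j\mathsf C_{\lambda_j}\mathring P(\xi)$ plus an independent standard Gaussian vector. Let $\lambda_{j+1}$ be the conditional law of $\xi$ given all observations so far. Finally put $\lambda=\lambda_j$, with $j$ uniform in $\{0,\dots,j_*-1\}$. We write $\mathbb E$ for the resulting expectation, so $\mathbb E\lambda=\mu$.

Split $\mathring P=\mathring P^{\rm hi}+\mathring P^{\rm lo}$ according to whether the eigenvalues of $\mathsf C_\lambda$ exceed $S_j^{-2/3}$. The two parts are uncorrelated.

**Lemma 5.1.** $\mathbb E\operatorname{tr}\mathsf C_\lambda^{\rm hi}\le CL/j_*$.

*Proof.* Let $\mathcal F(\lambda)$ be the average over $t$ of the minimum of (10). It is $O(L)$. At the minimizers for $\lambda_j$, the gradient for $\lambda_{j+1}$ is $-\lambda_{j+1}(\mathring P)$. Its components have operator norm at most one, and the Hessian is bounded along a unit gradient step. So in expectation $\mathcal F$ decreases by at least $c\,\mathbb E|\lambda_{j+1}(\mathring P)|^2$.

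The variance of a conditional mean is at least that of the best linear predictor. Here the latter is $\operatorname{tr}\big(S_j^2\mathsf C^4(1+S_j^2\mathsf C^3)^{-1}\big)\ge\frac12\operatorname{tr}\mathsf C^{\rm hi}$. Now sum over $j$. ∎

Let $\alpha\in[0,1]$ be a smooth function of $z$, equal to $0$ for $z\le\delta$ and to $1$ for $z\ge2\delta$. Define $F(\mu)$ to be the point of $X$ minimizing
$$(1-\alpha)\operatorname{dist}(\cdot,F_1)^2+\alpha\,\mathbb E\sum_tc_t\operatorname{dist}(\cdot,y_t)^2 .$$
Let $\mathsf L\ge1$ be half the Hessian at $F$, and put $Y_t'=\log_Fy_t$.

Modulo scalars, $X$ is the fixed set of a finite group of isometries preserving the convex sets $\{e^Yo:\|Y\|\le s\}$. Thus $F$ is the center of mass in $\mathcal Y$ of a symmetrized distribution. It follows that $\|\log_oF\|$ and $\|Y_t'\|$ are $O(L)$. Operator concavity of the logarithm gives
$$\log\det\mathsf L\ge\alpha\,\mathbb E\sum_tc_t\operatorname{tr}_{\mathfrak p}\log(\operatorname{ad}Y_t'\coth\operatorname{ad}Y_t').\tag{11}$$

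### 5.2 The differential

Let $\mathcal J_t$ be parallel translation from $y_t$ to $F$, composed with $\operatorname{ad}Y_t'/\sinh\operatorname{ad}Y_t'$. The function $s/\sinh s$ is the Fourier transform of a probability density with finite variance. Hence $\mathcal J_t$ is an average of unitary conjugations.

Let $T_2$ have as its kernel the projection to $T_FX$ of
$$\mathbb E\Big[\sum_t\frac{c_t}{2t(1-t)}\,\mathcal J_t\mathring P_t\ \Big|\ \xi\Big].$$
The matrices $Q_t=\mathcal J_tP_t^{y_t}$ satisfy $0\le Q_t\le1$ and $\tau(Q_t)=t$. Therefore
$$\tau\big((Q_s-s)(Q_t-t)\big)\le\min(s,t)-st .$$
The right side is the value for nested projections, and its integral is $1/12$. Centering and conditioning decrease $L^2$ norms, so
$$\|T_2\|_2^2\le(1+\epsilon)n.\tag{12}$$
Put $\mathsf f=\mathbb E\operatorname{avg}\tau(\kappa_t)\le2$.

**Lemma 5.2.** *There is a contraction $\mathcal J$ such that*
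$$\mathsf L\,dF=(1-\alpha)\mathcal J\,dF_1+\alpha T_2+R_2,\qquad\Phi(R_2)\le C(\alpha\mathsf f)^{1/6}n+\epsilon n+C\Lambda .$$

*Proof.* Differentiating the equation for $F$ gives $(1-\alpha)\mathcal J\,dF_1$, the projection of $\alpha\,\mathbb E\sum c_t\mathcal J_t\,dy_t$, and terms from the variation of the weights.

The observations have density $\mu(\varpi)$ with respect to standard Gaussian measure, and $\lambda=\varpi\mu/\mu(\varpi)$. Here $\varpi(\xi)$ is a product of Gaussian likelihoods whose shifts have norm at most $S_i$. All its positive and negative moments are bounded independently of $d$.

In a basis diagonalizing $Y=Y_t$, the Hessian of (10) is $\mathsf h-2\mathsf E$. Here $\mathsf EB=\lambda(\mathring P_tB\mathring P_t)$, and $\mathsf h$ multiplies the $(i,j)$ entry by
$$a_i+a_j+(\bar P_i-\bar P_j)^2,\qquad a_i=\bar P_i(1-\bar P_i)+\kappa_i\ge t(1-t).$$
Implicit differentiation gives
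$$(\mathsf h-2\mathsf E)\,dy_t=\lambda\big(\mathring P_t\,(f+d\log\varpi)\big)+\mathsf N\,dx,\tag{13}$$
where $\mathsf N$ multiplies the $(i,j)$ entry by $2\beta\cosh(Y_i+Y_j)\le2\sqrt{\kappa_i\kappa_j}$. We estimate four kinds of error.

*Variation of the weights.* Regard differentials as operators on $L^2(\mu)\oplus\mathfrak p$, the second summand being $dx$. Use $|\cdot|_\tau$ on matrix targets. Induction on $j$, using (13), shows that the differentials of $Y_t$, $\mathring P(\xi)$, $\mathsf C_\lambda$ and $\log\varpi(\xi)$ have Hilbert–Schmidt norms with all moments bounded independently of $d$. The terms containing $d\varpi$ or $d\mu(\varpi)$ are therefore averages of rank-one operators of total norm $O(\sqrt n)$. By Lemma 4.1(2) they cost $o(n)+\Lambda$. The term containing $d\alpha$ has rank one and costs $O(\log n)+\Lambda$.

*Removal of $\mathsf E$.* Write $\mathsf E=\mathsf E^{\rm hi}+\mathsf E^{\rm lo}$ and use the resolvent identity. The formula $\mathsf h^{-1}=\int_0^\infty e^{-s\mathsf h}\,ds$ shows that $\mathsf h^{-1}$ is a positive semidefinite Schur multiplier. Hence $\|\mathsf h^{-1}\mathring P_t\|\le Ck$.

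Since the two parts are uncorrelated, $\mathsf E^{\rm hi}B=\lambda(\mathring P_t^{\rm hi}B\mathring P_t)$. Thus $|\mathsf E^{\rm hi}B|_\tau^2\le k\operatorname{tr}\mathsf C^{\rm hi}\,\|B\|^2$. By Lemma 5.1, the resulting change in the kernel has squared norm at most $C_{k,\beta}\,n/j_*$.

Next, $\|\mathsf E^{\rm lo}\|_2\le dkS_j^{-1/3}$. Its contribution has trace norm at most $C'nS_j^{-1/3}$, where $C'$ depends only on $k,\beta,S_0,\dots,S_{j-1}$.

For the term containing $dx$, use $\|\mathsf E\|_2\le dk(\operatorname{tr}\mathsf C^{\rm hi}+S_j^{-1/3})$ and Lemma 4.1(2). Our order of choices makes the total of these errors at most $\frac12\epsilon n+\Lambda$.

*The term $\mathsf N\,dx$.* We have $\mathbb E\sum c_t\|\mathsf h^{-1}\mathsf N\|_2\le C\mathsf f\sqrt n$. Apply Lemma 4.1(2).

*Replacement of $\mathsf h$ by $2\sigma$, where $\sigma=t(1-t)$.* The multiplier $1-2\sigma/\mathsf h$ lies between $0$ and $\min(1,C(\kappa_i+\kappa_j)/\sigma)$. Therefore
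$$\lambda\big(|(1-2\sigma\mathsf h^{-1})\mathring P_t|_\tau^2\big)\le\min\big(\sigma,C\tau(\kappa_t)/\sigma^2\big)\le C\tau(\kappa_t)^{1/3}.$$
This costs $C\alpha\mathsf f^{1/6}n$. What remains is $\alpha T_2$. ∎

### 5.3 The gain from curvature

**Lemma 5.3.** *If $\alpha\mathsf f\ge f_0$, then $\log\det\mathsf L\ge c(f_0)\,n\log L$.*

*Proof.* By convexity,
$$\lambda(B_t(y_t))\le-\tau(Y_t\,\beta\sinh2Y_t)\le-\tfrac14L\big(\tau(\kappa_t)-2\sqrt\beta\big).$$
Since $|\mu(v)|_\tau=o(1)$, convexity also gives $\operatorname{avg}\mu(B_t(F))\ge-CL(1/k+o(1))$. The function $B_t$ is invariant under scalars and is $1$-Lipschitz for $|\cdot|_\tau$. Hence $\mathbb E\operatorname{avg}|Y_t'-\tau Y_t'|_\tau\ge cf_0L$.

As $\|Y_t'\|\le CL$, this gives $\mathbb E\sum c_t|Y_t'-\tau Y_t'|_\tau^2\ge c(f_0)L^2$. For $|s|\le CL$ we have $\log(s\coth s)\ge cs^2L^{-2}\log L$. Now apply (3) and (11). ∎

For Hermitian $Y$, let $\hat Y$ be obtained by subtracting a median eigenvalue and then truncating the eigenvalues to $[-1,1]$. Then $|\hat Y|_\tau^2\le2|\hat Y-\tau\hat Y|_\tau^2$. Put
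$$\mathsf g=\mathbb E\sum_tc_t|\hat Y_t'|_\tau^2+\frac1n\sum_i(\sigma_i(T_2)-1)^2 .$$
Since $\log(s\coth s)\ge c\min(s^2,1)$, inequalities (3), (11) and (12) give
$$\alpha\|T_2\|_1-\log\det\mathsf L\le\alpha n(1+\epsilon-c\,\mathsf g).\tag{14}$$

We measure clustering by
$$\mathcal M=\int_0^1\big\|\mu\big((P_t-t)^{\otimes2}\big)\big\|_2\,dt,$$
computed with $|\cdot|_\tau$. The triangle inequality and (5) give
$$z\le C\mathcal M+o(1),\qquad\|\pi(A_2+A_3)\|_2^2\le Cn\mathcal M^2+o(n).\tag{15}$$

**Lemma 5.4.** *If $\mathsf f\le\sqrt{f_0}$, then $\mathcal M\le C(\mathsf g^{2/3}+\epsilon)$.*

*Proof.* Put $\mathsf e=\mathsf g^{2/3}+\epsilon$. The projections onto a subspace and onto its image under $e^Y$ differ by $O(|\hat Y|_\tau)$. To see this, write $Y$ as a scalar, plus $\hat Y$, plus a commuting matrix of rank at most $d|\hat Y|_\tau^2$. In the same way, $\mathcal J_t$ moves a projection by $O(|\hat Y_t'|_\tau)$. Hence
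$$|\mathcal J_tP_t^{y_t}-P_t^F|_\tau^2\le C\min\big(|\hat Y_t'|_\tau^2,\ t(1-t)\big).$$
Splitting at $t(1-t)=\mathsf g^{1/3}$ shows that the average of the right side is $O(\mathsf e)$. Also $|\bar P_t-t|_\tau^2\le\tau(\kappa_t)$.

So the kernel of $T_2$ is within $C\sqrt{n\mathsf e}$ of $v^F$, the function $v$ at the base point $F$. That kernel has mean zero. By Mirsky's inequality,
$$|\mu(v^F)|_\tau^2\le C\mathsf e,\qquad\|\mu(v^F\otimes v^F)^{1/2}-1\|_2^2\le Cn\mathsf e .$$

Write $F=e^Uo$. By (3), $\mu(|[v^F,\hat U]|_\tau^2)\ge c|\hat U|_\tau^2-C\mathsf e$. Move each flag from its position at $F$ to its position at $o$, first by $e^{s\hat U}$ and then by $e^{s(U-\hat U)}$.

Both generators are increasing functions of $U$. Along the flow of such a generator $B$,
$$\frac d{ds}\tau(P\hat U)=\frac1d\sum_{i,j}|P_{ij}|^2(B_i-B_j)(\hat U_i-\hat U_j)\ge0 .$$
During the first move $|[P,\hat U]|_\tau$ changes by a bounded factor. Therefore
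$$c\,\mu(|[v^F,\hat U]|_\tau^2)\le\tau\big((\mu(v)-\mu(v^F))\hat U\big)\le C\sqrt{\mathsf e}\,|\hat U|_\tau .$$
It follows that $|\hat U|_\tau^2\le C\mathsf e$.

Thus $P_t-t$ differs from $\mathcal J_t\mathring P_t$ by $O(\mathsf e)$ in mean square. By Lemma 5.1, the average Hilbert–Schmidt norm of $\lambda(\mathring P_t^{\otimes2})$ is at most $\epsilon$. Since $\mu=\mathbb E\lambda$, the lemma follows. ∎

**Proposition 5.5.** *If $\alpha>0$, then*
$$\Phi(\mathsf L\,dF)-n-\log\det\mathsf L\le-c\delta^{3/2}n+C\Lambda .$$

*Proof.* In all cases $\Phi(\mathsf L\,dF)\le Cn+C\Lambda$. If $\alpha\mathsf f\ge f_0$, Lemma 5.3 therefore suffices. Assume that $\alpha\mathsf f<f_0$, so that $\Phi(R_2)\le2\epsilon n+C\Lambda$.

Since $z\ge\delta$, we have $\mathcal T\ge c\delta n$ and $\mathcal M\ge c\delta$. If $\alpha\le\sqrt{f_0}$, Proposition 4.2 suffices. Otherwise $\mathsf f\le\sqrt{f_0}$, and Lemma 5.4 gives $\mathsf g\ge c\mathcal M^{3/2}$. If $\alpha=1$, apply (14).

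Suppose that $\alpha<1$, so that $z\le2\delta$. Proposition 4.2 and (15) give $\rho/n\le C\min(\mathcal M^2,\delta^{1/100})$. For small $\delta$, it follows that $\rho\log(en/\rho)$ is an arbitrarily small multiple of both $\mathcal T$ and $n\mathsf g$. By Proposition 4.2 and (14), the left side in the statement is at most
$$-c\big((1-\alpha)\mathcal T+\alpha n\mathsf g\big)+C\epsilon n+C\Lambda .$$
This is enough, since $\epsilon\ll\delta^{3/2}$. ∎

## 6. The Jacobian estimate

It remains to remove $\Lambda$. We show that a nearly singular Hessian forces many small singular values of $dF$.

Put $\ell_i=\log(1/k_i)$. In this section exponents in expressions $n^C$ may depend on the parameters of §5.

**Lemma 6.1.** *Given $C_2$, there is $C_*$ with the following property for large $r_0$. If $k_1<n^{-C_*}$, then the singular values of $dF$ below $n^{-1}$ satisfy*
$$\sum\log(1/\sigma_i)\ge C_2(\Lambda+1).$$

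*Proof.* Here $\zeta$ vanishes near $\mu$, so $\pi=\mu$ and $\mathsf K=\mu(A)$. Write $dF=T'+T''dx$, where $T'$ is the differential with the base point held fixed.

With the base point fixed, $F$ is built from finitely many operations. These are averages, smooth functions of bounded matrices, Gaussian integrals, and minimizations with Hessian bounded below. Its first two derivatives, with respect to reweighting or moving the points of $\mu$, are therefore bounded by $n^C$. The construction commutes with every unitary matrix that normalizes $\mathfrak p$.

*Step 1: an approximate symmetry.* Let $\iota$ be an involution of $\mathfrak p$ given by such a matrix, with $(-1)$-eigenspace of dimension $n_-$. Suppose that $\mu(|\iota v-v|^2)\le s^2$. Comparing $\mu$ with $\iota_*\mu$ shows that
$$(1-\iota)T',\qquad(1-\iota)T_0,\qquad[\iota,T''],\qquad[\iota,\mathsf K]$$
all have norm at most $n^Cs$.

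Let $\mathcal U$ be spanned by the eigenvectors of $\mathsf K$ with eigenvalue below $s^{1/4}$. Restrict to variations for which $dx$ and $\iota\,dx$ are orthogonal to $\mathcal U$. This imposes at most $2\dim\mathcal U$ conditions. For unit variations of this kind we get in turn
$$|dx|\le n^Cs^{-1/4},\qquad|(1-\iota)dx|\le n^Cs^{1/2},\qquad|(1-\iota)dF|\le n^Cs^{1/2}.$$
So $dF$ has at least $n_--2\dim\mathcal U$ singular values below $n^Cs^{1/2}$.

*Step 2: finding the symmetry.* Let $Y$ lie in a closed Weyl chamber, with simple roots $\alpha_j$ and dual basis $\omega_j$. Conjugation by $e^{i\pi\omega_j}$ acts on the root space of $\alpha$ by $(-1)^{\alpha(\omega_j)}$. It is an involution as in Step 1, with $n_-\ge r$. Since $0\le\alpha(\omega_j)\le\alpha(Y)/\alpha_j(Y)$ for positive roots,
$$\mu(|\iota v-v|^2)\le C\langle\mathsf KY,Y\rangle/\alpha_j(Y)^2 .$$

Fix $\epsilon'$ small in terms of $C_2$. Let $n_1$ be the number of indices with $\ell_i\ge\epsilon'\ell_1$.

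Suppose first that $n_1<\epsilon'r$. Then $\Lambda\le3\epsilon'r\ell_1$. Take for $Y$ a unit eigenvector for $k_1$, and choose $j$ with $\alpha_j(Y)\ge n^{-C}$. We may take $s=n^Ce^{-\ell_1/2}$, and then $\dim\mathcal U\le n_1$. Step 1 gives $r/2$ singular values below $e^{-\ell_1/5}$, which suffices.

Suppose next that $n_1\ge\epsilon'r$. The nonzero eigenvalues of $A$ are at least $c/d$. So, for some $\xi$, the first $n_1$ eigenvectors lie within $n^Ce^{-\epsilon'\ell_1/2}$ of the Cartan subspace $\ker A(\xi)$. Project their span to that subspace, and use its standard coordinates.

Set $\lfloor n_1/2\rfloor$ coordinates equal to zero, and let $Y$ be an extreme point of the resulting section of the unit cube. After a change of sign, at least $n_1/4$ coordinates of $Y$ equal $1$. Order $Y$ into a chamber. Between the ones and the zeros there is a simple root with $\alpha_j(Y)\ge1/r$. Counting the roots that are differences of two coordinates gives $n_-\ge n_1^2/10$.

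Now $s=n^Ce^{-\epsilon'\ell_1/2}$ and $\dim\mathcal U\le2r$. Step 1 gives $c\epsilon'^2r^2$ singular values below $e^{-\epsilon'\ell_1/5}$. Since $\Lambda\le2r\ell_1$, this suffices for large $r$. ∎

**Theorem 6.2 (The Jacobian estimate).** *For $X$ as in Theorem A, the map $F:\mathcal P\to X$ is $G$-equivariant and $C^1$ for the total variation norm. Its differential on $L^2(\pi)$ satisfies*
$$\operatorname{Jac}dF\le1 .$$
*Along any sequence of measures with $\operatorname{Jac}dF\to1$, all singular values of $dF$ tend to $1$, and eventually $k_1\ge n^{-C_*}$.*

*Proof.* In the thin case put $\alpha=0$. When $\alpha=0$ we have $\mathsf L=1$ and $dF=dF_1$. Propositions 4.2 and 5.5 give, in every case,
$$\Phi(\mathsf L\,dF)-n-\log\det\mathsf L\le C\Lambda .$$
If $k_1<n^{-C_*}$, then Lemma 6.1, the bound $\|\mathsf L\|\le CL$ and (7) give $\log\operatorname{Jac}dF\le-1$.

Suppose that $k_1\ge n^{-C_*}$. If $\alpha>0$, then $\Lambda=o(n)$, and Proposition 5.5 again gives $\log\operatorname{Jac}dF\le-1$. If $\alpha=0$, then $\Lambda\le C_*\min(\rho,2r)\log n=o(\mathcal T)$. Proposition 4.2 gives $\Phi(dF)\le n$, and (7) gives $\operatorname{Jac}dF\le1$.

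If $\operatorname{Jac}dF\to1$, we are eventually in this last case. By (7) the singular values are at least $1-o(1)$ along the sequence. Their product is at most one, so they all tend to one. ∎

## 7. Finishing the proof of Theorem A

Assume that $\deg f\ne0$. After passing to finite covers, we may assume that $\pi_1(M)$ lies in the identity component of $\operatorname{Isom}(X)$.

### 7.1 The inequality

Fix $y_0\in\widetilde N$ and $s>h(g)$. For $y\in\widetilde N$ put
$$\mu_y=\frac{\sum_\gamma e^{-s\,d(y,\gamma y_0)}\,\nu_{f_*(\gamma)o}}{\sum_\gamma e^{-s\,d(y,\gamma y_0)}},$$
with sums over $\pi_1(N)$. The map $y\mapsto F(\mu_y)$ is equivariant and locally Lipschitz. It descends to a map $F_s:N\to M$ homotopic to $f$.

For almost every $y$, the derivative of $\mu_y$ in a direction $e$ is $(\mathsf S_ye-\mu_y(\mathsf S_ye))\mu_y$. For each $\xi$, the covector $e\mapsto(\mathsf S_ye)(\xi)$ is an average of covectors of norm $s$. Hence $\mathsf S_y:T_yN\to L^2(\pi)$ has Hilbert–Schmidt norm at most $s$, whichever probability measure $\pi$ is used.

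By Theorem 6.2 and the arithmetic–geometric mean inequality,
$$|\operatorname{Jac}F_s|\le\operatorname{Jac}dF\cdot\det(\mathsf S_y^*\mathsf S_y)^{1/2}\le\Big(\frac s{\sqrt n}\Big)^n=\Big(\frac s{h(g_0)}\Big)^n .$$
Therefore
$$|\deg f|\operatorname{Vol}(M)\le\int_N|\operatorname{Jac}F_s|\le\Big(\frac s{h(g_0)}\Big)^n\operatorname{Vol}(N).$$
Let $s$ decrease to $h(g)$.

### 7.2 The case of equality

Scale $g$ so that $h(g)=\sqrt n$. Then $\operatorname{Vol}(N)=|\deg f|\operatorname{Vol}(M)$, and $|\operatorname{Jac}F_s|\to1$ in measure. By Theorem 6.2 and the equality case of the mean inequality, $\|dF_s\|\to1$ in measure. Moreover, the set where $k_1\ge n^{-C_*}$ has measure tending to $\operatorname{Vol}(N)$.

Along a unit speed path in $N$, the quantities $|\dot x|$, $|\dot k_1|$ and $|\dot F_s|$ are at most $C(X)/k_1$. So $k_1\ge\frac12n^{-C_*}$ on a neighborhood of fixed radius of the set just described. For $s$ near $h(g)$ that neighborhood is all of $N$. The maps $F_s$ are therefore uniformly Lipschitz.

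A subsequence converges uniformly, and weakly in $W^{1,2}$, to a map homotopic to $f$. Since $\|dF_s\|\to1$ in measure, the limit is $1$-Lipschitz.

We now use [BCG2, Appendix C]: a $1$-Lipschitz map $F_0:N\to M$ between closed oriented $n$-manifolds with $\operatorname{Vol}(N)=|\deg F_0|\operatorname{Vol}(M)$ is a Riemannian covering. So the limit lifts to an isometry $\widetilde N\to X$.

This isometry is equivariant for a finite index normal subgroup of the original $\pi_1(N)$. A lattice has trivial centralizer in $\operatorname{Isom}(X)$, so it is equivariant for all of $\pi_1(N)$. It therefore descends to a covering homotopic to the original $f$. Conversely, a locally homothetic covering clearly gives equality. ∎
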